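# Volume and Geometric Genus of Hypersurface Singularities

Claude

*Autonomous unpublished manuscript*

## §0. Introduction

Let $(X,x)$ be a normal complex hypersurface singularity of dimension $n\ge 2$. We assume that $X$ has canonical singularities away from $x$, as happens when the singularity is isolated. For a resolution $\pi:\widetilde X\to X$ we put
$$\gamma_m=\operatorname{length}\big(\omega_X^{m}/\pi_*\omega_{\widetilde X}^{m}\big)_x,\qquad p_g=\gamma_1,\qquad \operatorname{vol}(X,x)=\limsup_{m\to\infty}\frac{n!\,\gamma_m}{m^n}.$$
These are the plurigenera, the geometric genus and the canonical volume of the singularity ([Is], [Fu]).

For $n=2$ the volume is $-K^2$, where $K$ is the canonical cycle of the minimal resolution, and Enokizono ([En]) proved that $-K^2\le 6p_g$. Through Laufer's formula this is a Durfee-type inequality for the Milnor number $\mu$. In higher dimension the two questions separate. The Durfee–Saito inequality $(n+1)!\,p_g<\mu$ (see [LYZ]) bounds $p_g$ from above. We know of no bound for the volume in terms of $p_g$ when $n\ge3$.

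Here we obtain such a bound in every dimension. If $p_g>0$, then (Theorem 3.1)
$$(n+1)!\,p_g\ \ge\ \operatorname{vol}(X,x)+2^n-n-1,$$
and the coefficient $(n+1)!$ is optimal.

The problem has a global counterpart. Let $Y$ be a smooth projective $n$-fold whose Albanese map is birational onto its image. Barja, Pardini and Stoppino proved that $\operatorname{vol}(Y)\ge\frac52\,n!\,\chi(\omega_Y)$ and asked about the sharp constant ([BPS], Question 7.13). The expected value is $(n+1)!$, which smooth ample divisors in abelian varieties attain. Du and Ling ([DL]) recently proved this for surfaces, confirming a conjecture of Reid.

We prove it in every dimension for resolutions of ample divisors with arbitrary isolated singularities, and for some complete intersections, and we describe the equality case (Theorem 4.1). We do not answer the question of [BPS] in general; Remark 4.2 says where the argument stops.

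Both results come from a Castelnuovo-type inequality for complete intersection curve singularities (Theorem 1.2). We restrict an ideal to a thickened curve, multiply $n+1$ of its elements, and bound the vanishing order of the product by duality on the curve. The thickening is provided by Frobenius powers, through results of Kunz ([Ku]) and Fedder ([Fe]). The passage to positive characteristic is described in the Appendix. Characteristic $p$ is also used, in a different way, in the work on Durfee's inequality ([LYZ]). Along the way we obtain a refinement of Lech's inequality (Theorem 2.2).

## §1. A general inequality

Let $V$ be a smooth variety of dimension $N=n+1\ge2$ over an algebraically closed field $k$. Let $(R,\mathfrak m)$ be its local ring at a closed point $x$, and write $\ell$ for length.

By a *complete intersection curve* $C$ through $x$ we mean an ideal $\mathfrak g=(g_1,\dots,g_n)\subseteq\mathfrak m$ such that $B=R/\mathfrak g$ is reduced of dimension one. If $\overline B$ is the normalization of $B$ and $I\subset R$ is an $\mathfrak m$-primary ideal, we put
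$$\delta(C)=\ell(\overline B/B),\qquad (I\cdot C)=\ell(\overline B/I\overline B).$$

In characteristic $p$, for $q=p^e$, we write $J^{[q]}$ for the ideal generated by the $q$-th powers of the elements of $J$. An additive map $\psi$ from a ring to itself is *$q^{-1}$-linear* if $\psi(b^qy)=b\,\psi(y)$ for all $b,y$.

We start with a form of Fedder's lemma ([Fe]).

**Lemma 1.1.** *Let $k$ have characteristic $p$ and let $R=k[[x_1,\dots,x_N]]$. Let $g_1,\dots,g_n$ be a regular sequence generating $\mathfrak g$, and put $G=g_1\cdots g_n$ and $B=R/\mathfrak g$. Let $J\supseteq\mathfrak g$ be an ideal, and let $h\in R$ satisfy $hG^{q-1}\in J^{[q]}$. Then $\psi(hB)\subseteq JB$ for every $q^{-1}$-linear map $\psi:B\to B$.*

*Proof.* The monomials with all exponents less than $q$ form a basis of $R$ over $R^q$. Let $\Phi:R\to R$ be the $q^{-1}$-linear map sending $(x_1\cdots x_N)^{q-1}$ to $1$ and the other basis elements to $0$. Every $q^{-1}$-linear endomorphism of $R$ has the form $y\mapsto\Phi(wy)$. For ideals $\mathfrak b,\mathfrak b'$ we have $\Phi(\mathfrak b)\subseteq\mathfrak b'$ if and only if $\mathfrak b\subseteq\mathfrak b'^{[q]}$.

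By freeness, $\psi$ lifts to a map $y\mapsto\Phi(wy)$, and this map sends $\mathfrak g$ into $\mathfrak g$. Hence
$$w\in(\mathfrak g^{[q]}:\mathfrak g)=\mathfrak g^{[q]}+(G^{q-1}),$$
where the equality holds because the $g_i$ form a regular sequence. Therefore $whR\subseteq J^{[q]}$, and so $\Phi(whR)\subseteq J$. $\square$

**Theorem 1.2.** *For every $\mathfrak m$-primary ideal $I\subset R$ and every complete intersection curve $C$ through $x$,*
$$N!\,\ell(R/I)\ \ge\ N\,(I\cdot C)-2\delta(C).$$

*Proof.* By Proposition A.1 we may assume that $k$ has characteristic $p>0$. Completion changes none of the three numbers, so we take $R=k[[x_1,\dots,x_N]]$. Then $\overline B=\prod_j k[[t_j]]$. Let $v_j$ be the order of vanishing on the $j$-th branch, and write $\delta=\delta(C)$.

The dualizing module $\omega_B$ consists of the meromorphic differentials $\eta$ on the branches such that $\sum_j\operatorname{Res}_j(b\eta)=0$ for all $b\in B$ ([Se], Chapter IV). It contains all the regular differentials on the branches. Since $B$ is Gorenstein, $\omega_B=B\omega_0$ is free of rank one. If $c_j$ is the order of the pole of $\omega_0$ on the $j$-th branch, then
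$$\sum_j c_j=2\delta. \tag{1}$$

Fix $q=p^e$ and put $G=g_1\cdots g_n$.

**Claim 1.** *If $J\supseteq\mathfrak g$ is $\mathfrak m$-primary and $hG^{q-1}\in J^{[q]}$, then $v_j(h)\ge q\,(v_j(J)-c_j)$ for every $j$.*

*Proof of Claim 1.* The iterated Cartier operator acts on each branch by
$$\mathcal C\Big(\sum_i a_it^i\,dt\Big)=\sum_i a_{qi-1}^{1/q}\,t^{i-1}dt .$$
It satisfies $\mathcal C(b^q\eta)=b\,\mathcal C(\eta)$ and $\operatorname{Res}\mathcal C(\eta)=(\operatorname{Res}\eta)^{1/q}$. Hence it preserves $\omega_B$. The rule $\mathcal C(y\omega_0)=\psi(y)\omega_0$ then defines a $q^{-1}$-linear map $\psi:B\to B$.

We may assume that $v_j(h)$ is finite, and we write $v_j(h)=qa+b$ with $0\le b<q$. Let $\eta$ be the differential equal to $t_j^{q-1-b}dt_j$ on the $j$-th branch and to $0$ on the others. It is regular, so $\eta=r\omega_0$ with $r\in B$.

On the $j$-th branch $h\eta$ has order $q(a+1)-1$, so $\mathcal C(h\eta)$ has order exactly $a$. On the other hand $\mathcal C(h\eta)=\psi(hr)\omega_0$, and $\psi(hr)\in JB$ by Lemma 1.1. Thus $a\ge v_j(J)-c_j$. Since $v_j(h)\ge qa$, the claim follows. $\square$

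Order $\mathbb N^n$ by total degree, breaking ties lexicographically. This order is compatible with addition. For $\alpha\in\mathbb N^n$ let $\mathfrak g_{\ge\alpha}$ be the ideal generated by the monomials $g^\beta$ with $\beta\ge\alpha$, and define $\mathfrak g_{>\alpha}$ in the same way.

The module $\mathfrak g^d/\mathfrak g^{d+1}$ is free over $B$ on the monomials of degree $d$. So $\mathfrak g_{\ge\alpha}/\mathfrak g_{>\alpha}$ is free of rank one over $B$, with basis $g^\alpha$. Write the image of $I^{[q]}\cap\mathfrak g_{\ge\alpha}$ in this quotient as $\mathfrak a_\alpha g^\alpha$. Then $\mathfrak a_\alpha$ is an ideal of $B$ containing $I^{[q]}B$.

The ideals $\mathfrak g_{\ge\alpha}$ induce a filtration of $R/I^{[q]}$ with successive quotients $B/\mathfrak a_\alpha$. Also $\ell(R/I^{[q]})=q^N\ell(R/I)$, because $R$ is free of rank $q^N$ over $R^q$ ([Ku]). Therefore
$$q^N\,\ell(R/I)\ \ge\ \sum_{|\alpha|\le q-1}\ell(B/\mathfrak a_\alpha). \tag{2}$$

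**Claim 2.** *If $\alpha^1,\dots,\alpha^N\in\mathbb N^n$ have sum $\sigma=(q-1,\dots,q-1)$, then*
$$\sum_{i=1}^N\ell(B/\mathfrak a_{\alpha^i})\ \ge\ q\,\big(N(I\cdot C)-2\delta\big)-N\delta .$$

*Proof of Claim 2.* Let $h_1,\dots,h_N\in R$ represent arbitrary elements of $\mathfrak a_{\alpha^1},\dots,\mathfrak a_{\alpha^N}$. There are $s_i\in I^{[q]}$ with $s_i\equiv h_ig^{\alpha^i}$ modulo $\mathfrak g_{>\alpha^i}$. The product $s_1\cdots s_N$ lies in $(I^N)^{[q]}$, and
$$s_1\cdots s_N\equiv h_1\cdots h_N\,G^{q-1}\pmod{\mathfrak g_{>\sigma}}.$$
Every $\beta>\sigma$ has a coordinate at least $q$, so $\mathfrak g_{>\sigma}\subseteq\mathfrak g^{[q]}$. Hence
$$h_1\cdots h_N\,G^{q-1}\in(I^N+\mathfrak g)^{[q]} .$$

Fix a branch $j$ and choose each $h_i$ of minimal order on it. Claim 1, applied to $J=I^N+\mathfrak g$, gives
$$\sum_{i=1}^N v_j(\mathfrak a_{\alpha^i})\ \ge\ q\,\big(Nv_j(I)-c_j\big).$$
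Summing over $j$ and using (1), we get
$$\sum_{i=1}^N\ell(\overline B/\mathfrak a_{\alpha^i}\overline B)\ \ge\ q\,\big(N(I\cdot C)-2\delta\big).$$
For any ideal $\mathfrak a$ of $B$, the cokernel of $B/\mathfrak a\to\overline B/\mathfrak a\overline B$ has length at most $\delta$. This proves the claim. $\square$

Let $\Xi$ be the set of families $\xi=(\xi_i)_{i\in\mathbb Z/N}$ of nonnegative integers with sum $q-1$. It has $\binom{q-1+n}{n}$ elements. For $i\in\mathbb Z/N$ put
$$\alpha^i(\xi)=(\xi_{i+1},\dots,\xi_{i+n}).$$
For fixed $\xi$, these $N$ vectors have sum $\sigma$. For fixed $i$, the map $\xi\mapsto\alpha^i(\xi)$ is a bijection from $\Xi$ onto $\{\alpha:|\alpha|\le q-1\}$.

Adding the inequalities of Claim 2 over $\Xi$ and using (2), we obtain
$$N\,q^N\ell(R/I)\ \ge\ \binom{q-1+n}{n}\Big[\,q\big(N(I\cdot C)-2\delta\big)-N\delta\,\Big].$$
Dividing by $q^N$ and letting $e\to\infty$ gives the theorem. $\square$

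## §2. Ideals of finite colength

From now on $k=\mathbb C$. We shrink $V$ to an affine neighbourhood of $x$ and regard $I$ as an ideal sheaf cosupported at $x$.

Choose a projective birational morphism $\rho:V'\to V$, with $V'$ smooth, which is an isomorphism away from $x$ and for which
$$I\mathcal O_{V'}=\mathcal O_{V'}(-Z),\qquad \mathfrak m\mathcal O_{V'}=\mathcal O_{V'}(-M)$$
are invertible. Put $K=K_{V'/V}$. The divisors $Z$, $M$, $K$ are effective and supported on the projective variety $\rho^{-1}(x)$. The divisors $-Z$ and $-M$ are globally generated.

The numbers
$$e_j=Z\cdot(-M)^j\cdot(-Z)^{n-j}\qquad(0\le j\le n)$$
are the mixed multiplicities $e(\mathfrak m^{[j]},I^{[N-j]})$. They are positive integers ([Te]). We have $e_0=e(I)$, the Hilbert–Samuel multiplicity, and $e_1=M\cdot(-Z)^n$. We also put
$$\kappa(I)=K\cdot(-Z)^n .$$

**Lemma 2.1.** *Let $\mathfrak c$ be an ideal sheaf cosupported at $x$, with $\mathfrak c\mathcal O_{V'}=\mathcal O_{V'}(-W)$. Let $g_1,\dots,g_n$ be general linear combinations of a finite set of generators of $\mathfrak c$. Then:*

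*(a) The $g_i$ define a complete intersection curve $C$ through $x$. Its strict transform $\widetilde C\subset V'$ is its normalization, and avoids any prescribed closed subset of $\rho^{-1}(x)$ of dimension less than $n$.*

*(b) $D\cdot\widetilde C=D\cdot(-W)^n$ for every divisor $D$ supported on $\rho^{-1}(x)$.*

*(c) $2\delta(C)=(nW-K)\cdot(-W)^n$.*

*Proof.* Write $\operatorname{div}(\rho^*g_i)=W+H_i$. The $H_i$ are general members of a base point free system. By Bertini's theorem, $\widetilde C=H_1\cap\dots\cap H_n$ is a smooth curve. It meets $\rho^{-1}(x)$ in a finite set and misses the prescribed subset. This gives (b).

Away from $x$, the scheme $C$ is isomorphic to $\widetilde C$. So $C$ has dimension one, and it is a generically reduced complete intersection. Hence it is reduced. The map $\widetilde C\to C$ is finite and birational, which gives (a).

Let $\Omega$ be a local generator of $\omega_V$. The residue $\omega_0$ of $\Omega/(g_1\cdots g_n)$ generates the dualizing sheaf of $C$. The pull-back of $\Omega/(g_1\cdots g_n)$ has divisor $K-nW-\sum H_i$. So $\omega_0$ has divisor $(K-nW)|_{\widetilde C}$ over a neighbourhood of $x$. Now (c) follows from (1), which holds in every characteristic. $\square$

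**Theorem 2.2.** *For every $\mathfrak m$-primary ideal $I\subset R$,*
$$N!\,\ell(R/I)\ \ge\ e(I)+\kappa(I)+\sum_{j=2}^{n}\binom nj e_j .$$

*Proof.* Apply Lemma 2.1 to $\mathfrak c=\mathfrak mI$, so that $W=Z+M$. The resulting curve has $(I\cdot C)=Z\cdot(-W)^n$, and Theorem 1.2 gives
$$N!\,\ell(R/I)\ \ge\ (NZ-nW+K)\cdot(-W)^n=(Z+K')\cdot(-Z-M)^n,$$
where $K'=K-nM$.

The divisor $K'$ is effective. Indeed, suppose that a prime divisor $E$ has coefficient $m\ge1$ in $M$. The wedge product of the differentials of $N$ local parameters at $x$ vanishes along $E$ to order at least $Nm-1$, and $Nm-1\ge nm$.

Since $-Z$ and $-M$ are globally generated, every term in the expansion of $K'\cdot(-Z-M)^n$ is nonnegative. Hence
$$K'\cdot(-Z-M)^n\ \ge\ K'\cdot(-Z)^n=\kappa(I)-ne_1 .$$
Finally $Z\cdot(-Z-M)^n=\sum_{j=0}^n\binom nje_j$. Adding the two contributions gives the result. $\square$

**Remark 2.3.** Lech's inequality ([Le]) is $N!\,\ell(R/I)\ge e(I)$. It has been refined by adding mixed multiplicities of $I$ and $\mathfrak m$. Huneke, Smirnov and Validashti ([HSV]) proved $N!\,\ell(R/I)\ge e(\mathfrak mI)$ for $N\ge4$, and Ma and Smirnov ([MS], §7) obtained a sharp form for $N=3$.

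The term $\kappa(I)$, which is the one needed in §3, is of a different kind. By Lemma 2.1 it equals $n\,e(I)-2\delta(C)$ for the curve $C$ cut out by general elements of $I$. It is not controlled by $e_1,\dots,e_n$: for $I=(x_1,\dots,x_n,x_N^a)$ these are all equal to $1$, while $\kappa(I)=na$.

## §3. Hypersurface singularities

Let $n\ge2$, and let $X=\{f=0\}\subset V$ be a normal divisor through $x$, with canonical singularities away from $x$. If $p_g=0$, then $x$ is canonical as well and $\operatorname{vol}(X,x)=0$.

**Theorem 3.1.** *(a) If $p_g>0$, then*
$$(n+1)!\,p_g\ \ge\ \operatorname{vol}(X,x)+2^n-n-1 .$$

*(b) For each $n\ge2$, the supremum of $\operatorname{vol}(X,x)/p_g$ over the isolated hypersurface singularities of dimension $n$ with $p_g>0$ is $(n+1)!$.*

*Proof.* (a) We use the adjoint ideal $I=\operatorname{adj}(X)\subseteq\mathcal O_V$ ([La], 9.3.47 and 9.3.48). Take any log resolution $\tau:V''\to V$ of $X$ on which the strict transform $\widetilde X$ is smooth, and write $\tau^*X=\widetilde X+F''$. Then
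$$I=\tau_*\mathcal O_{V''}(K_{V''/V}-F''),$$
and, with $\pi=\tau|_{\widetilde X}$, there is an exact sequence
$$0\longrightarrow\omega_V\longrightarrow\omega_V(X)\otimes I\longrightarrow\pi_*\omega_{\widetilde X}\longrightarrow0 .$$
Thus $f\in I$ and $\pi_*\omega_{\widetilde X}=I\omega_X$. In particular $I$ is cosupported at $x$, and
$$p_g=\ell(R/I). \tag{3}$$

Take $\rho$, $Z$, $K$ for this ideal as in §2. Write $\rho^*X=X'+F$, where $X'$ is the strict transform. Choosing $V''$ to dominate $V'$, we see from the description of $I$ that
$$F\le Z+K. \tag{4}$$

**Claim.** $\operatorname{vol}(X,x)\le e(I)+\kappa(I)$.

*Proof of the Claim.* A product of $m$ regular canonical forms on $\widetilde X$ is a regular $m$-canonical form. So $I^m\omega_X^m\subseteq\pi_*\omega^m_{\widetilde X}$, and $\gamma_m\le\ell(\mathcal O_{X,x}/I^m\mathcal O_{X,x})$. Hence
$$\operatorname{vol}(X,x)\le e(I\mathcal O_{X,x}).$$

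Apply Lemma 2.1 to $\mathfrak c=I$. The set $X'\cap\rho^{-1}(x)$ has dimension less than $n$, so we may assume that $\widetilde C$ avoids it. Then $f$ is a nonzerodivisor in $B=R/(g_1,\dots,g_n)$, and the $g_i$ form a system of parameters of $\mathcal O_{X,x}$ contained in $I\mathcal O_{X,x}$. It follows that
$$e(I\mathcal O_{X,x})\ \le\ \ell(B/fB)=\ell(\overline B/f\overline B)=F\cdot\widetilde C=F\cdot(-Z)^n .$$
By (4) and the global generation of $-Z$, the last number is at most $(Z+K)\cdot(-Z)^n=e(I)+\kappa(I)$. $\square$

Now (3), Theorem 2.2 and the Claim give
$$(n+1)!\,p_g\ \ge\ \operatorname{vol}(X,x)+\sum_{j=2}^n\binom nje_j .$$
Since each $e_j\ge1$, the sum is at least $2^n-n-1$.

(b) By (a), the supremum is at most $(n+1)!$. Let $X$ be the affine cone over a smooth hypersurface of degree $d>n$ in $\mathbb P^n$. The blow-up of the vertex is a resolution, and its exceptional divisor has discrepancy $n-d$. So $\pi_*\omega^m_{\widetilde X}=\mathfrak m^{m(d-n)}\omega_X^m$, and
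$$p_g=\binom d{n+1},\qquad \operatorname{vol}(X,x)=d\,(d-n)^n .$$
The ratio tends to $(n+1)!$ as $d\to\infty$. $\square$

**Remark 3.2.** We add three complements.

(i) For an isolated singularity one can also form plurigenera by allowing logarithmic poles along the exceptional divisor. These are at most $\gamma_m$. So Theorem 3.1(a) also holds for the logarithmic volume of Wahl, Ishii and Fulger ([Wa], [Is], [Fu]).

(ii) For an isolated singularity of dimension $n\ge3$ with $p_g>0$, Theorem 3.1 and [LYZ] place the geometric genus between two other invariants:
$$\operatorname{vol}(X,x)<(n+1)!\,p_g<\mu .$$

(iii) Suppose that $X$ is a normal local complete intersection of dimension $n$ and codimension $r$ in a smooth variety, canonical away from $x$, with $p_g>0$. Then
$$r\cdot\operatorname{vol}(X,x)\le(n+r)!\,p_g .$$

To see this, write $\pi_*\omega_{\widetilde X}=\mathfrak a\omega_X$, and choose $\pi$ so that $\mathfrak a\mathcal O_{\widetilde X}=\mathcal O(-Z)$. Then $K_{\widetilde X/X}+Z$ is effective. Let $C\subset X$ be cut out by $n-1$ general elements of $\mathfrak a$. As in Lemma 2.1, $C$ is a complete intersection curve with $(\mathfrak a\cdot C)=e(\mathfrak a)$ and
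$$2\delta(C)=\big((n-1)Z-K_{\widetilde X/X}\big)\cdot\widetilde C\le n\,e(\mathfrak a).$$
Theorem 1.2, applied in dimension $n+r$ to the preimage of $\mathfrak a$, gives $(n+r)!\,p_g\ge r\,e(\mathfrak a)$. Finally $e(\mathfrak a)\ge\operatorname{vol}(X,x)$ as in the Claim.

This constant is not optimal in general. For $n=2$ and $r\ge 2$ a better one follows from [En].

## §4. Subvarieties of abelian varieties

**Theorem 4.1.** *Let $X$ be a normal Gorenstein projective variety of dimension $n\ge2$ with $K_X$ nef. Assume that $X$ has finitely many non-canonical points, say $s$ of them, and that each is a hypersurface singularity. Let $\pi:Y\to X$ be a resolution.*

*(a) We have*
$$\operatorname{vol}(Y)-(n+1)!\,\chi(\omega_Y)\ \ge\ K_X^n-(n+1)!\,\chi(\omega_X)+(2^n-n-1)\,s .$$

*(b) If $X$ is a complete intersection of $c\ge1$ ample divisors in an abelian variety, then*
$$\operatorname{vol}(Y)\ \ge\ (n+1)!\,\chi(\omega_Y)+(2^n-n-1)\,s .$$
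*Moreover, $\operatorname{vol}(Y)=(n+1)!\,\chi(\omega_Y)$ if and only if $c=1$ and $X$ has canonical singularities.*

*In particular, (b) applies to every ample divisor with isolated singularities in an abelian variety of dimension $n+1\ge3$.*

*Proof.* (a) Let $x_1,\dots,x_s$ be the non-canonical points. For each $m\ge1$ the sheaf $\omega_X^m/\pi_*\omega_Y^m$ is supported on them and has length $\sum_i\gamma_m(X,x_i)$.

For $m=1$, the Grauert–Riemenschneider vanishing theorem gives
$$\chi(\omega_Y)=\chi(\omega_X)-\sum_ip_g(X,x_i).$$
For every $m$ we have $h^0(Y,\omega_Y^m)\ge h^0(X,\omega_X^m)-\sum_i\gamma_m(X,x_i)$. Since $K_X$ is nef, $h^0(X,\omega_X^m)=K_X^n\,m^n/n!+O(m^{n-1})$. Hence
$$\operatorname{vol}(Y)\ \ge\ K_X^n-\sum_i\operatorname{vol}(X,x_i).$$
It remains to apply Theorem 3.1(a) at each $x_i$.

(b) Let $X=D_1\cap\dots\cap D_c$, so that $K_X=(D_1+\dots+D_c)|_X$. For $a\in\mathbb N^c$ with $|a|=n$ put
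$$D^{(a)}=D_1^{a_1+1}\cdots D_c^{a_c+1},$$
which is positive. By the Koszul complex and Riemann–Roch on the abelian variety, $\chi(\omega_X)$ is the degree of the top component of $\prod_j(e^{D_j}-1)$. So
$$\chi(\omega_X)=\sum_{|a|=n}\frac{D^{(a)}}{\prod_j(a_j+1)!},\qquad K_X^n=\sum_{|a|=n}\frac{n!\,D^{(a)}}{\prod_ja_j!}.$$
The ratio of corresponding terms is $n!\prod_j(a_j+1)$. This is at least $(n+1)!$, with equality exactly when only one $a_j$ is nonzero. Since $n\ge2$, we conclude that $K_X^n\ge(n+1)!\,\chi(\omega_X)$, with equality if and only if $c=1$.

Together with (a), this proves the inequality. Since $2^n-n-1>0$, it also shows that $\operatorname{vol}(Y)=(n+1)!\,\chi(\omega_Y)$ forces $c=1$ and $s=0$. Conversely, if $c=1$ and $s=0$, then $\operatorname{vol}(Y)=K_X^n$ and $\chi(\omega_Y)=\chi(\omega_X)$, so equality holds.

Finally, a divisor of dimension $n\ge 2$ with isolated singularities in a smooth variety is normal and Gorenstein. An ample one is connected, hence irreducible. This gives the last assertion. $\square$

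**Remark 4.2.** In Theorem 4.1(b) the Albanese map of $Y$ is birational onto its image. For $n=2$ the inequality $\operatorname{vol}(Y)\ge6\chi(\omega_Y)$ is contained in [DL]. For $n\ge3$ the theorem raises the constant $\frac52\,n!$ of [BPS] to the sharp value $(n+1)!$ for these varieties, however bad the $s$ singular points are.

The proof uses that the non-canonical locus is finite. When this locus has positive dimension, Theorem 3.1 can be applied to transversal slices, and it then controls the generic length of $\omega_X/\pi_*\omega_Y$ along each component. It does not control the Euler characteristic of that sheaf, which is what the question of [BPS] requires. We have no proof in that case.

## Appendix. Reduction to positive characteristic

We keep the notation of §1 and record the specialization used in the proof of Theorem 1.2.

**Proposition A.1.** *Let $(V,x,I,C)$ be as in Theorem 1.2, over a field $k$ of characteristic zero. Then there are data of the same kind over an algebraically closed field of positive characteristic, with the same values of $N$, $\ell(R/I)$, $(I\cdot C)$ and $\delta(C)$.*

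*Proof.* Shrink $V$ to an affine variety on which $I$ is cosupported at $x$ and the $g_i$ define a reduced curve $C$, smooth away from $x$. Let $\nu:\overline C\to C$ be the normalization.

Choose models of $V$, $x$, $I$, the $g_i$ and $\nu$ over a finitely generated subring $\Lambda\subset k$. By generic smoothness and generic freeness, after inverting one nonzero element of $\Lambda$ we may assume the following.

1. $V$ and $\overline C$ are smooth over $\Lambda$, of relative dimensions $N$ and $1$.
2. The map $\nu$ is finite, and $\mathcal O_C\to\nu_*\mathcal O_{\overline C}$ is injective.
3. The modules $\mathcal O_V/I$, $\ \nu_*\mathcal O_{\overline C}/I\nu_*\mathcal O_{\overline C}$ and $\nu_*\mathcal O_{\overline C}/\mathcal O_C$ are killed by a power of the ideal of the section $x$. They are free over $\Lambda$, of ranks $\ell(R/I)$, $(I\cdot C)$ and $\delta(C)$ respectively.

Pass to the geometric fibre over a closed point of $\operatorname{Spec}\Lambda$, which has positive characteristic. The injection in 2 stays injective, because its cokernel is flat over $\Lambda$. Hence the fibre of $C$ is a reduced curve cut out by $n$ equations, and the fibre of $\overline C$ is its normalization. By 3, the three lengths are unchanged. $\square$
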